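\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{algorithm,algorithmicx}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\opt}{\mathsf{OPT}_{\mathrm{on}}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\lpon}{\mathsf{LP}_{\mathrm{on}}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\round}{\textsc{Round}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Example}[Theorem]{Example}

\title{Optimal Philosopher Inequalities for Submodular and XOS Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

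\begin{document}
\maketitle

\begin{abstract}
A philosopher inequality compares an efficient online algorithm with the best online algorithm of unlimited computing power. For online combinatorial allocation with submodular agents, Sun, Tang, and Wang (SODA 2026) obtained the ratio $0.5+10^{-16}$ by rounding an online configuration LP with demand oracles. For XOS agents they showed that this LP cannot give more than $0.5$, and they asked for a stronger relaxation.

For submodular agents and every fixed $\epsilon>0$, we give a polynomial-time $(1-1/e-\epsilon)$-approximation to the optimal online algorithm. It needs only value oracles, and with value oracles $1-1/e$ is the best possible ratio. We also raise the ratio against the online configuration LP to $1-e^{-3/4}>0.527$. For XOS agents, we prove that no polynomial-time algorithm beats $0.5$ by a constant unless $\mathsf{NP}\subseteq\mathsf{BPP}$, even with two agents and demand oracles.
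\end{abstract}

\section{Introduction}

In online combinatorial allocation, $m$ items are divided among $T$ agents who arrive in a known order. Agent $t$ draws a valuation $v_t:2^{[m]}\to\mathbb{R}_{\ge0}$ from a known distribution, independently of the others. The algorithm sees $v_t$ when she arrives, and must at once give her a set $S_t$ of the remaining items. Its reward is $\sum_t v_t(S_t)$.

\emph{Prophet inequalities} compare the expected reward with the offline optimum. The best ratio is $0.5$ for one item~\cite{KS78,SC84}, and it remains $0.5$ for submodular and XOS agents~\cite{FGL15,DFKL20}. This barrier comes from not knowing the future.

\emph{Philosopher inequalities} compare the reward with the optimal online algorithm, so the only barrier is computation. Papadimitriou, Pollner, Saberi, and Wajc~\cite{PPSW24} beat $0.5$ for unit-demand agents, and later work reached $0.678$~\cite{BDL22,NSW25,BDPSW25}. Braun, Kesselheim, Pollner, and Saberi~\cite{BKPS24} obtained $0.5115$ for $k$-demand agents. Sun, Tang, and Wang~\cite{STW26} were the first to beat $0.5$ for all submodular agents. To our knowledge, their ratio of $0.5+10^{-16}$ has not been improved.

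\subsection{Our Results}

Our main result determines the best ratio for submodular agents given by value oracles.

\begin{Theorem*}[Informal Theorem~\ref{thm:main}]
For submodular agents and every fixed $\epsilon>0$, there is a polynomial-time $(1-1/e-\epsilon)$-approximation to the optimal online algorithm that uses only value oracles.
\end{Theorem*}

When all distributions are point masses, the problem is offline submodular welfare maximization. There, a ratio of $1-1/e+\epsilon$ takes exponentially many value queries~\cite{MSV08}, and is NP-hard for explicitly given valuations~\cite{KLMM08}. So the constant is optimal, and the online problem has the same approximation threshold as the offline one. The theorem also improves the ratio for $k$-demand agents with deterministic rewards.

The guarantee of~\cite{STW26} holds against a larger benchmark, the online configuration LP, and the exponent of its running time is an absolute constant. A second, simpler algorithm improves it on exactly those terms.

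\begin{Theorem*}[Informal Theorem~\ref{thm:lp}]
For submodular agents with demand oracles, there is a polynomial-time algorithm that obtains a $1-e^{-3/4}>0.527$ fraction of the online configuration LP.
\end{Theorem*}

For XOS agents, \cite{STW26} proved that the LP has integrality gap $0.5$ and left open whether another approach does better. We show that none does, so the ratio $0.5$ inherited from prophet inequalities~\cite{FGL15,DFKL20} is optimal.

\begin{Theorem*}[Informal Theorem~\ref{thm:xos}]
For XOS agents and every $\epsilon>0$, it is NP-hard to approximate the optimal online algorithm within $0.5+\epsilon$, even with demand oracles.
\end{Theorem*}

Three questions remain open. Our main algorithm has $\poly(1/\epsilon)$ in the exponent of its running time, and we do not know whether this is necessary. We do not claim that the ratio against the LP is tight. Finally, demand oracles allow a ratio slightly above $1-1/e$ offline~\cite{FV10}, and we do not know whether they do so online.

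\subsection{Our Techniques}

The philosopher inequalities above round a linear program that records how likely each item is to be available. Such a program cannot see which items are available together. Our main algorithm does not use it.

\paragraph{Prices from simulated futures.}
We run continuous greedy~\cite{Von08,CCPV11} on the tree of all histories, with the distorted objective of~\cite{Fel21,HFWK19}. In each of $R$ rounds, an agent requests a $1/R$ share of every item whose marginal value exceeds its price. The price is the conditional expectation of a charge that is known only after the last arrival. As in the martingale duality for optimal stopping~\cite{Rog02,HK04}, every online algorithm then pays at most the expected charge for an item. The charge follows a virtual queue~\cite{Nee10} of the item's excess demand in earlier rounds.

The tree is exponentially large, but a price in round $r$ can be estimated by simulating rounds $1,\dots,r-1$ on random futures. This takes polynomial time if $R$ is a constant. Nested simulation of constant depth was used by Chen and Goldberg~\cite{CG18} for optimal stopping, and by Cetin, Chen, and Goldberg~\cite{CCG25} and Zhang and Jaillet~\cite{ZJ25} for multistage linear and convex programs. The closest of these, \cite{CCG25}, treats normalized packing programs with sparse columns, with additive error $\epsilon T$. We need a multiplicative guarantee for a non-concave objective, with unit supplies and no bound on values or bundle sizes.

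\paragraph{Seeding.}
We show that constantly many rounds lose only a small fraction of $\Gamma=\sum_i\E[\max_t v_t(\{i\})]$. This can still be far more than the optimum. We therefore spend a small random sample of the items first, so that the remaining marginal values make $\Gamma$ comparable to the optimum. This step adapts the sampled greedy arguments of~\cite{KP09,KMVV15}.

\paragraph{Rounding the LP.}
The second algorithm rounds each item independently, at a rate proportional to the probability that the item is still available. Its analysis joins an item-by-item form of the correlation gap~\cite{CCPV11} with a supermartingale. Oliveira, Singh, and Singla~\cite{OSS26} earlier used a potential of the remaining supply in this way for divisible items. Our rate and potential are different, because they must also pay for the correlation gap.

\paragraph{Roadmap.}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:submod} gives the seeding step and derives the main theorem from an additive guarantee, which Section~\ref{sec:additive} proves. Section~\ref{sec:lp} rounds the LP, and Section~\ref{sec:xos} treats XOS agents.

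\subsection{Further Related Works}

\paragraph{Online optimum benchmark.}
For divisible items and concave valuations with diminishing returns, \cite{OSS26} gives a $2/3$-approximation. That result relies on concavity, and its ratio is unattainable for indivisible items with value oracles. For unit-demand agents, some constant ratio below $1$ is PSPACE-hard to achieve~\cite{PPSW24}.

\paragraph{Hardness of online allocation.}
Computational barriers at $0.5$ are known for coverage valuations with adversarially arriving items~\cite{KPV13}, and for XOS buyers in an adversarial model with free disposal~\cite{CD26}. In our lower bound, the distributions and the order are known.

\section{Preliminaries}\label{sec:prelim}

\subsection{Valuation Functions}
We use the model of~\cite{STW26}. Agent $t\in[T]$ has an independent type $k_t\in[K]$, equal to $k$ with probability $p_{t,k}$, and her valuation is $v_t=v_{t,k_t}$. Valuations are monotone, with $v(\varnothing)=0$. We assume $T\ge2$, adding a zero agent if needed, and put $n=TmK$. Running time counts arithmetic operations, random draws, and oracle calls.

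Write $v(S\mid A)=v(S\cup A)-v(A)$. A valuation is \emph{submodular} if $v(S\mid A)$ is nonincreasing in $A$. In that case $v(\cdot\mid A)$ is again monotone and submodular. A valuation is \emph{XOS} if it is a maximum of nonnegative additive functions. A \emph{value oracle} returns $v(S)$. A \emph{demand oracle} takes item prices and returns a set maximizing value minus price.

Let $\opt$ be the expected reward of the optimal online algorithm. By backward induction we may take this algorithm to be deterministic. It gives agent $t$ a set $S^*_t$ that depends only on $k_1,\dots,k_t$.

\subsection{Online Configuration LP}
The program $\lpon$ of~\cite{STW26} has variables $x_{t,k,S}\ge0$ and maximizes $\lp(x)=\sum_{t,k,S}x_{t,k,S}\,v_{t,k}(S)$ subject to
\begin{gather}
\sum_{t,k}\sum_{S\ni i}x_{t,k,S}\le1\quad\forall i,\qquad\qquad \sum_S x_{t,k,S}\le p_{t,k}\quad\forall t,k,\notag\\
\sum_{S\ni i}x_{t,k,S}\le p_{t,k}\Big(1-\sum_{s<t}\sum_{k'}\sum_{S\ni i}x_{s,k',S}\Big)\quad\forall t,k,i.\label{eq:online}
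\end{gather}

\begin{Lemma}[{\cite[Observation 2.1 and Lemma 2.2]{STW26}}]\label{lem:solve}
Given demand oracles, an optimal solution $x^*$ of $\lpon$ with $\poly(n)$ nonzero entries can be found in $\poly(n)$ time. It satisfies $\lp(x^*)\ge\opt$.
\end{Lemma}

\subsection{Submodular Functions}
The \emph{multilinear extension} of $v$ is $F(c)=\E[v(X)]$ for $c\in[0,1]^m$, where $X$ contains each item $i$ independently with probability $c_i$. We write $F_t$ for the extension of $v_t$. For $i\in S$, let $w_S(i)=v(S\cap[i])-v(S\cap[i-1])$, so that $v(S)=\sum_{i\in S}w_S(i)$.

\begin{Claim}\label{clm:basic}
Let $v$ be monotone and submodular.
\begin{enumerate}
\item[(a)] $F$ is affine in each coordinate. The derivative $\partial_iF(c)=\E[v(\{i\}\mid X\setminus\{i\})]$ lies in $[0,v(\{i\})]$ and is nonincreasing in $c$.
\item[(b)] For every $S$, we have $\sum_{i\in S}\partial_iF(c)\ge\sum_{i\in S}(1-c_i)\,\partial_iF(c)\ge v(S)-F(c)$.
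\item[(c)] For $A\subseteq S$, we have $v(A)\ge\sum_{i\in A}w_S(i)$. Hence a random subset of $S$ that contains each element with probability at least $\rho$ has expected value at least $\rho\,v(S)$.
\end{enumerate}
\end{Claim}
\begin{proof}
These facts are standard. Part (a) follows by conditioning on $X\setminus\{i\}$. For (b), note that $(1-c_i)\partial_iF(c)=\E[v(\{i\}\mid X)]$ and $\sum_{i\in S}v(\{i\}\mid X)\ge v(S)-v(X)$. For (c), add the elements of $A$ in increasing order. Each $i$ adds at least $w_S(i)$.
\end{proof}

\section{Submodular Philosopher Inequality}\label{sec:submod}

\begin{Theorem}\label{thm:main}
For submodular agents and every $\epsilon\in(0,1)$, there is a randomized online algorithm with expected reward at least $(1-1/e-\epsilon)\cdot\opt$. It uses only value oracles and runs in time $(n/\epsilon)^{O(\epsilon^{-6})}$.
\end{Theorem}

\subsection{Additive Guarantee and Motivating Instance}
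For an instance $\I$, define
\[
\bar v_i=\max_{t\in[T]}v_t(\{i\})\qquad\text{and}\qquad\Gamma(\I)=\sum_{i\in[m]}\E[\bar v_i].
\]
Submodular functions are subadditive, so $\opt(\I)\le\Gamma(\I)$. Section~\ref{sec:additive} proves the following lemma.

\begin{Lemma}\label{lem:additive}
For every submodular instance $\I$ and integer $B\ge2$, there is an online algorithm with expected reward at least
\[
(1-1/e)\cdot\opt(\I)-\frac6B\cdot\Gamma(\I).
\]
It uses only value oracles and runs in time $(nB)^{O(B^3)}$.
\end{Lemma}

The lemma alone does not suffice.

\begin{Example}
Suppose one agent has value $1$ for every nonempty set, and all others have value zero. Then $\opt=1$, whereas $\Gamma=m$.
\end{Example}

Here $\Gamma$ is large because the items are substitutes. Once the agent holds one item, all her marginal values vanish. The next step has a similar effect on every instance.

\subsection{Seeding and Proof of Theorem~\ref{thm:main}}
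Algorithm~\ref{alg:seed} runs before any agent arrives. It sets aside a random set $Q$ of items and promises a \emph{seed} $Z_{t,k}\subseteq Q$ to each type of each agent.

\begin{algorithm}[h]
\caption{\textsc{Seeding with parameter $\delta\in(0,1)$}}\label{alg:seed}
\begin{algorithmic}[1]
\State Set $Q=\varnothing$ and $Z_{t,k}=\varnothing$ for all $t,k$.
\For{$i=1,\dots,m$}
\State Sort the pairs $(t,k)$ by nonincreasing $\mu_{t,k}=v_{t,k}(\{i\}\mid Z_{t,k})$.
\State Let $P$ be the longest prefix with $\sum_{(t,k)\in P}p_{t,k}<1/3$, and let $j$ be the next pair.
\State Choose $J_i\in\{P,\{j\}\}$ to maximize $G_i=\sum_{(t,k)\in J_i}p_{t,k}\,\mu_{t,k}$.
\State With probability $\delta$, add $i$ to $Q$ and to $Z_{t,k}$ for every $(t,k)\in J_i$.
\EndFor
\end{algorithmic}
\end{algorithm}

Let $\Sigma=\sum_{t,k}p_{t,k}v_{t,k}(Z_{t,k})$. The \emph{residual instance} $\I'$ has items $[m]\setminus Q$, the same type probabilities, and valuations $v'_{t,k}(S)=v_{t,k}(S\mid Z_{t,k})$. We honor the promises in order of arrival, so agent $t$ receives $Y_t=Z_{t,k_t}\setminus\bigcup_{s<t}Z_{s,k_s}$.

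\begin{Lemma}\label{lem:seed}
For every outcome of Algorithm~\ref{alg:seed}, we have $\E[\sum_tv_t(Y_t)]\ge\frac23\Sigma$. Moreover, over the coins of the algorithm,
\[
\E[\Sigma+\opt(\I')]\ge(1-\delta)\cdot\opt(\I)\qquad\text{and}\qquad\E[\Gamma(\I')]\le\frac9\delta\cdot\opt(\I).
\]
\end{Lemma}
\begin{proof}
Fix the outcome, condition on $k_t=k$, and take $i\in Z_{t,k}$. If $J_i$ is a single pair, no other agent is promised $i$. Otherwise, an earlier agent is promised $i$ with probability less than $1/3$, by independence and a union bound. Claim~\ref{clm:basic}(c) gives the first assertion. Since the sets $Y_t$ form an online allocation, we also get $\Sigma\le\frac32\opt(\I)$.

The sets $S_t^*\setminus Q$ form an online allocation for $\I'$. For fixed $Q$, therefore,
\[
\Sigma+\opt(\I')\ge\E\Big[\sum_tv_t\big(Z_{t,k_t}\cup(S^*_t\setminus Q)\big)\Big]\ge\E\Big[\sum_tv_t(S_t^*\setminus Q)\Big].
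\]
Averaging over $Q$ with Claim~\ref{clm:basic}(c) gives the second assertion.

For the last, consider iteration $i$ and put $\tau=\mu_j$. The pairs in $P\cup\{j\}$ have total probability at least $1/3$, and pairs outside $P$ have $\mu_{t,k}\le\tau$. Hence
\[
\E_{k_1,\dots,k_T}\big[\max_t\mu_{t,k_t}\big]\le\tau+\sum_{(t,k)\in P}p_{t,k}(\mu_{t,k}-\tau)\le3\sum_{(t,k)\in P\cup\{j\}}p_{t,k}\,\mu_{t,k}\le6G_i.
\]
The seeds only grow, so $v'_{t,k}(\{i\})\le\mu_{t,k}$. Thus $\Gamma(\I')\le6\sum_iG_i$. On the other hand, $\Sigma=\sum_{i\in Q}G_i$, and the coin of item $i$ is independent of $G_i$. It follows that $\E[\Gamma(\I')]\le\frac6\delta\E[\Sigma]\le\frac9\delta\opt(\I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta=\epsilon/2$ and $B=\lceil216/\epsilon^2\rceil$. Run Algorithm~\ref{alg:seed}, and then run the algorithm of Lemma~\ref{lem:additive} on $\I'$. If the latter assigns $S_t$ to agent $t$, give her $Y_t\cup S_t$. Since $Y_t\subseteq Z_{t,k_t}$, submodularity gives
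\[
v_t(Y_t\cup S_t)\ge v_t(Y_t)+v'_{t,k_t}(S_t).
\]
By the two lemmas and $2/3>1-1/e$, the expected reward is at least
\[
\E\Big[\frac23\Sigma+\Big(1-\frac1e\Big)\opt(\I')-\frac6B\Gamma(\I')\Big]\ge\Big(\Big(1-\frac1e\Big)(1-\delta)-\frac{54}{\delta B}\Big)\opt(\I).
\]
This is at least $(1-1/e-\epsilon)\opt(\I)$. The running time is dominated by that of Lemma~\ref{lem:additive}.
\end{proof}

\section{Algorithm with Additive Error: Proof of Lemma~\ref{lem:additive}}\label{sec:additive}

Write $\Gamma=\Gamma(\I)$ and set
\[
R=B^3,\qquad N=(9B^3T^2mK)^2,\qquad\gamma_r=(1+1/R)^{r-1-R}\quad(1\le r\le R+1).
\]
Each agent goes through all $R$ rounds when she arrives. In round $r$, agent $t$ makes requests $y^r_t\in\{0,1\}^m$. Her fractional bundle becomes $c^r_t=c^{r-1}_t+y^r_t/R$, starting from $c^0_t=0$. For item $i$, define its \emph{load}, \emph{queue}, and \emph{charge} in round $r$ by
\[
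\ell^r_i=\sum_ty^r_{t,i},\qquad q^1_i=0,\quad q^{r+1}_i=\max\{q^r_i+\ell^r_i-1,\,0\},\qquad\pi^r_i=\frac{\bar v_i\,q^r_i}{B^2}.
\]
The charge $\pi^r_i$ depends on all $T$ agents, but only on rounds before $r$.

Let $\F_t$ be generated by $k_1,\dots,k_t$ and the coins used in all rounds of agents $1,\dots,t$. The \emph{price} of item $i$ for agent $t$ in round $r$ is
\[
\phi^r_{t,i}=\E[\pi^r_i\mid\F_t].
\]
Algorithm~\ref{alg:round} estimates it by simulation. Rare types can carry most of the value, so the simulation draws types from the smoothed distribution $\tilde p_{s,k}=(1-\frac1T)p_{s,k}+\frac1{TK}$ and then reweights.

\begin{algorithm}[h]
\caption{$\round(r,t)$}\label{alg:round}
\begin{algorithmic}[1]
\For{$N$ independent trials}
\State Copy the types of agents $1,\dots,t$ and their requests in rounds $1,\dots,r-1$.
\State Draw fictitious types $k_s\sim\tilde p_s$ for $s>t$, and put $\Lambda=\prod_{s>t}p_{s,k_s}/\tilde p_{s,k_s}$.
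\State On the copy, for $s=t+1,\dots,T$, run $\round(1,s),\dots,\round(r-1,s)$ with fresh coins.
\State For every $i$, record $\Lambda\pi^r_i$, with $\pi^r_i$ computed on the copy.
\EndFor
\State Let $\hat\phi^r_{t,i}$ be the average of the $N$ values recorded for $i$.
\State Set $c=c^{r-1}_t$ and $y^r_t=0$.
\For{$i=1,\dots,m$}
\State Estimate $g^r_{t,i}:=\partial_iF_t(c)$ by the average $\hat g^r_{t,i}$ of $N$ samples, using Claim~\ref{clm:basic}(a).
\If{$\sum_{s<t}y^r_{s,i}<B$ and $\gamma_r\hat g^r_{t,i}>\hat\phi^r_{t,i}$}
\State Set $y^r_{t,i}=1$ and increase $c_i$ by $1/R$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

The online algorithm is as follows. At the start, it draws an independent uniform number $U_i\in[R]$ for every item. When agent $t$ arrives, it runs $\round(1,t),\dots,\round(R,t)$. The real requests for item $i$ are numbered $1,2,\dots$ in the order they are made, and the item goes to the agent who makes request number $U_i$, if there is one. The numbers $U_i$ are never used in $\round$ and are not part of $\F_t$.

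\paragraph{Feasibility and running time.}
Each item is allocated at most once, to the agent currently present. A call in round $r$ makes recursive calls only to earlier rounds, so the procedure is well defined. If $C_r$ bounds the cost of a call in round $r$, then $C_r\le NT\sum_{r'<r}C_{r'}+\poly(n,B)$. The total time is therefore $(NT+1)^R\cdot\poly(n,B)=(nB)^{O(B^3)}$.

\paragraph{Bounding the sampling error.}
Let $e^r_{t,i}=|\hat g^r_{t,i}-g^r_{t,i}|+|\hat\phi^r_{t,i}-\phi^r_{t,i}|$.

\begin{Claim}\label{clm:error}
For every $r$, we have $\sum_{t,i}\E[e^r_{t,i}]\le\Gamma/B$.
\end{Claim}
\begin{proof}
An average of $N$ independent samples from $[0,M]$ deviates from its mean by at most $M/\sqrt N$ in expectation. The samples for $g^r_{t,i}$ lie in $[0,v_t(\{i\})]$, so $\E|\hat g^r_{t,i}-g^r_{t,i}|\le\Gamma/\sqrt N$.

The charge $\pi^r_i$ is a function of the types and the coins of rounds before $r$. The coins of all other rounds are independent of these. Thus $\phi^r_{t,i}$ is the expectation of $\pi^r_i$ given only $k_1,\dots,k_t$ and the coins of rounds before $r$ for agents $1,\dots,t$. Condition on this information. Since $\Lambda$ is the likelihood ratio, the recorded values are independent with mean $\phi^r_{t,i}$.

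Loads are at most $B$, so $q^r_i\le RB$ and $\pi^r_i\le B^2\bar v_i$. We also have $\Lambda\le(1-1/T)^{-T}\le4$. For any $s>t$, bounding the $s$-th factor separately gives $\Lambda\le4TKp_{s,k_s}$. Since $p_{s,k}v_{s,k}(\{i\})\le\Gamma$ for all $s$ and $k$, every recorded value is at most
\[
4B^2\Big(\max_{s\le t}v_s(\{i\})+TK\,\Gamma\Big).
\]
This bound has expectation at most $8B^2TK\Gamma$. Hence $\E[e^r_{t,i}]\le9B^2TK\Gamma/\sqrt N=\Gamma/(BTm)$.
\end{proof}

\paragraph{Progress in one round.}
Let $W^r=\E[\sum_tF_t(c^r_t)]$. This is the reward that the first $r$ rounds would earn if every request could be met.

\begin{Claim}\label{clm:progress}
For every $r\in[R]$,
\[
\gamma_{r+1}W^r-\gamma_rW^{r-1}\ge\frac{\gamma_r}R\opt+\frac1R\sum_i\E\Big[\pi^r_i(\ell^r_i-1)-\frac{\bar v_i\ell^r_i}B\Big]-\frac{\Gamma}{RB}.
\]
\end{Claim}
\begin{proof}
We drop the superscript $r$ from $y,g,\phi,e,\pi,\ell$, and put $\xi_{t,i}=\one[i\in S^*_t]$. On every outcome,
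\begin{equation}\label{eq:pointwise}
y_{t,i}(\gamma_rg_{t,i}-\phi_{t,i})\ge\xi_{t,i}(\gamma_rg_{t,i}-\phi_{t,i})-e_{t,i}-\xi_{t,i}\frac{\bar v_i\ell_i}B.
\end{equation}
Indeed, if $\sum_{s<t}y_{s,i}<B$, then the request rule gives $(y_{t,i}-\xi_{t,i})(\gamma_r\hat g_{t,i}-\hat\phi_{t,i})\ge0$. Replacing the estimates by the true values costs at most $e_{t,i}$, as $\gamma_r\le1$. Otherwise $y_{t,i}=0$ and $\ell_i=B$, and \eqref{eq:pointwise} follows from $\gamma_rg_{t,i}-\phi_{t,i}\le\bar v_i$.

The items are processed one at a time, and each $g_{t,i}$ is evaluated at a point below $c^r_t$. Claim~\ref{clm:basic}(a) and (b) therefore give
\[
\sum_iy_{t,i}g_{t,i}=R\big(F_t(c^r_t)-F_t(c^{r-1}_t)\big),\qquad\sum_i\xi_{t,i}g_{t,i}\ge v_t(S^*_t)-F_t(c^r_t).
\]
Both $y_{t,i}$ and $\xi_{t,i}$ are $\F_t$-measurable. This is where we use that the benchmark is online. Since $\sum_t\xi_{t,i}\le1$ and $\pi_i\ge0$, the tower rule gives
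\[
\E\Big[\sum_ty_{t,i}\phi_{t,i}\Big]=\E[\pi_i\ell_i],\qquad\E\Big[\sum_t\xi_{t,i}\phi_{t,i}\Big]=\E\Big[\pi_i\sum_t\xi_{t,i}\Big]\le\E[\pi_i].
\]
Now sum \eqref{eq:pointwise} over $t$ and $i$, take expectations, and apply Claim~\ref{clm:error}:
\[
\gamma_rR(W^r-W^{r-1})-\sum_i\E[\pi_i\ell_i]\ge\gamma_r(\opt-W^r)-\sum_i\E[\pi_i]-\frac\Gamma B-\sum_i\frac{\E[\bar v_i\ell_i]}B.
\]
Dividing by $R$ and using $\gamma_{r+1}=\gamma_r(1+1/R)$ proves the claim.
\end{proof}

\paragraph{Paying for excess requests.}
The \emph{overflow} of item $i$ is $o_i=\max\{\frac1R\sum_r\ell^r_i-1,\,0\}$. The next claim shows that the charges nearly cover it.

\begin{Claim}\label{clm:queue}
On every outcome and for every item $i$,
\[
\frac1R\sum_{r=1}^R\Big(\pi^r_i(\ell^r_i-1)-\frac{\bar v_i\ell^r_i}B\Big)\ge\bar v_i\Big(o_i-\frac4B\Big).
\]
\end{Claim}
\begin{proof}
Drop the subscript $i$. We have $q^{R+1}\ge Ro$ and $\sum_r\ell^r\le R(1+o)$. Since $0\le\ell^r\le B$,
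\[
(q^{r+1})^2-(q^r)^2\le2q^r(\ell^r-1)+(\ell^r-1)^2\le2q^r(\ell^r-1)+B\ell^r+1.
\]
Summing over $r$ yields $2\sum_rq^r(\ell^r-1)\ge R^2o^2-BR(1+o)-R$. With $R=B^3$ and $B\ge2$, we get
\[
\frac1R\sum_r\Big(\frac{q^r(\ell^r-1)}{B^2}-\frac{\ell^r}B\Big)-o\ \ge\ \frac B2o^2-\frac{3(1+o)}{2B}-\frac1{2B^2}-o\ \ge\ \frac B2o^2-2o-\frac2B\ \ge\ -\frac4B.
\]
Multiplying by $\bar v$ finishes the proof.
\end{proof}

\paragraph{Putting everything together.}
Let $\tilde c_{t,i}$ be $1/R$ times the number of agent $t$'s requests for $i$ that are among the first $R$ requests for that item. Then $\tilde c_t\le c^R_t$ and $\sum_t(c^R_{t,i}-\tilde c_{t,i})=o_i$. Given $\F_T$, agent $t$ receives each item $i$ independently with probability $\tilde c_{t,i}$. By Claim~\ref{clm:basic}(a), the expected reward is
\[
\E\Big[\sum_tF_t(\tilde c_t)\Big]\ge W^R-\sum_i\E[\bar v_io_i].
\]
Sum Claim~\ref{clm:progress} over $r$, noting that $W^0=0$, $\gamma_{R+1}=1$, and $\sum_{r\le R}\gamma_r/R=1-\gamma_1$. Together with Claim~\ref{clm:queue}, this gives
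\[
W^R-\sum_i\E[\bar v_io_i]\ge(1-\gamma_1)\opt-\frac{5\Gamma}B.
\]
Finally, $\gamma_1=(1+1/R)^{-R}\le(1+1/R)/e\le1/e+1/B$ and $\opt\le\Gamma$. Lemma~\ref{lem:additive} follows.\qed

\section{Rounding the Online Configuration LP}\label{sec:lp}

\begin{Theorem}\label{thm:lp}
For submodular agents with demand oracles, there is an online algorithm that runs in $\poly(T,m,K)$ time and has expected reward at least $(1-e^{-3/4})\cdot\lp(x^*)$.
\end{Theorem}

Compute $x^*$ by Lemma~\ref{lem:solve}, and discard types of probability zero. After putting any slack on the empty set, $\{x^*_{t,k,S}/p_{t,k}\}_S$ is a distribution over bundles. Define
\[
z_{t,k,i}=\sum_{S\ni i}\frac{x^*_{t,k,S}}{p_{t,k}},\qquad b_{t,i}=1-\sum_{s<t}\sum_kp_{s,k}z_{s,k,i}\in[0,1].
\]
Constraint \eqref{eq:online} says that $z_{t,k,i}\le b_{t,i}$. The algorithm uses the function
\[
\beta(u)=\begin{cases}(1+u)^2/4-1/3&\text{if }2/\sqrt3-1\le u\le1,\\ u-1/3&\text{if }1\le u\le4/3.\end{cases}
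\]
It increases from $0$ to $1$, has slope at most $1$, and satisfies $\beta(u)<u$. For $u\le1$ we also have $\beta(u)\le u^2$, because the difference is $(3u-1)^2/12$.

\begin{algorithm}[h]
\caption{\textsc{Independent rounding of $x^*$}}\label{alg:lp}
\begin{algorithmic}[1]
\State Set $a_{1,i}=1$ for every item $i$.
\For{each arriving agent $t$ and each item $i$}
\State Set $\lambda_{t,i}=a_{t,i}/\beta^{-1}(b_{t,i})$ and $c_{t,i}=1-\exp(-\lambda_{t,i}z_{t,k_t,i})$.
\State If $i$ is available, give it to agent $t$ with probability $c_{t,i}/a_{t,i}$, independently.
\State Set $a_{t+1,i}=a_{t,i}-c_{t,i}$.
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Feasibility of Algorithm~\ref{alg:lp}.}
We have $c_{t,i}\le\lambda_{t,i}b_{t,i}<a_{t,i}$, so $a_{t,i}$ stays in $(0,1]$. Given the types, induction shows that item $i$ is available at time $t$ with probability $a_{t,i}$. Agent $t$ thus receives each item $i$ independently with probability $c_{t,i}$, and her expected value is $F_t(c_t)$.

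\medskip
The analysis has two ingredients. The first extends the $1-1/e$ correlation gap~\cite{CCPV11} to rates that differ between items.

\begin{Lemma}\label{lem:gap}
Let $v$ be monotone and submodular, and let $S$ be a random set with $\pr[i\in S]=z_i$. For $\lambda\in\mathbb{R}^m_{\ge0}$ and $c_i=1-e^{-\lambda_iz_i}$,
\[
F(c)\ge\E_S\Big[\sum_{i\in S}(1-e^{-\lambda_i})\,w_S(i)\Big].
\]
\end{Lemma}
\begin{proof}
For $s\ge0$, put $A_s=\{i:\lambda_i>s\}$, $c_i(s)=1-\exp(-\max\{\lambda_i-s,0\}z_i)$, and $H(s)=F(c(s))$. For all but finitely many $s$, Claim~\ref{clm:basic}(b) gives
\[
-H'(s)=\sum_{i\in A_s}z_i(1-c_i(s))\,\partial_iF(c(s))\ge\E_S[v(S\cap A_s)]-H(s).
\]
The function $H$ is continuous and vanishes for large $s$. By Claim~\ref{clm:basic}(c),
\[
F(c)=H(0)=\int_0^\infty e^{-s}\big(H(s)-H'(s)\big)\,ds\ge\int_0^\infty e^{-s}\,\E_S\Big[\sum_{i\in S\cap A_s}w_S(i)\Big]ds.
\]
The last integral is the claimed bound.
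\end{proof}

\begin{Lemma}\label{lem:super}
For all $t$ and $i$, we have $\E[e^{-\lambda_{t,i}}]\le e^{-3/4}$.
\end{Lemma}
\begin{proof}
Since $\lambda_{1,i}=3/4$, it suffices to show that $e^{-\lambda_{t,i}}$ is a supermartingale in $t$. Condition on $k_1,\dots,k_{t-1}$, and write
\[
a=a_{t,i},\quad b=b_{t,i}=\beta(u),\quad b'=b_{t+1,i}=\beta(u'),\quad z=z_{t,k_t,i}.
\]
Only $z$ is random. It lies in $[0,b]$ and has mean $\Delta=b-b'\le u-u'$. If $\Delta=0$ there is nothing to prove. Otherwise, with $h(z)=\exp\big((1-e^{-az/u})/u'\big)$, we must show
\begin{equation}\label{eq:goal}
\ln\E[h(z)]\le\frac a{u'}-\frac au=\frac{a(u-u')}{uu'}.
\end{equation}

\emph{Reduction to two points.} The sign of $h''(z)$ is that of $e^{-az/u}-u'$. So $h$ is convex and then concave on $[0,b]$, where either piece may be empty. Its least concave majorant is therefore a chord over some interval $[0,z_0]$, followed by $h$ itself. Put $\zeta=\max\{z_0,\Delta\}\le b$, $\rho=\Delta/\zeta$, and $\theta=(1-e^{-a\zeta/u})/u'$. By Jensen's inequality,
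\[
\ln\E[h(z)]\le G(\theta),\qquad\text{where }G(s)=\ln(1-\rho+\rho e^s).
\]

\emph{Bounding $G(\theta)$.} Convexity of the exponential gives $G'(s)=\rho/(\rho+(1-\rho)e^{-s})\le\rho e^{(1-\rho)s}$. For $y>0$, the inequality $\tanh(y/2)\le y/2$ can be written as
\[
\frac1{e^y-1}\ge\frac1y-\frac12,\qquad\text{or equivalently}\qquad\frac1{1-e^{-y}}\ge\frac1y+\frac12.
\]
Integrating the bound on $G'$ and using the first form gives $\rho/G(\theta)\ge1/\theta-(1-\rho)/2$. (For $\rho=1$ this is an equality.) The second form gives $1/\theta\ge uu'/(a\zeta)+u'/2$. Combining the two and multiplying by $\zeta$,
\[
\frac\Delta{G(\theta)}\ge\frac{uu'}a-\frac{\zeta(1-u')-\Delta}2.
\]
For \eqref{eq:goal}, we need the right side to be at least $\Delta uu'/(a(u-u'))$. As $a\le1$ and $\Delta\le u-u'$, it is enough to prove
\begin{equation}\label{eq:star}
2uu'\Big(1-\frac\Delta{u-u'}\Big)\ge\zeta(1-u')-\Delta.
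\end{equation}

\emph{Verifying \eqref{eq:star}.} The left side is nonnegative, so we may assume $u'<1$. Then $\zeta\le b'+\Delta$ and $b'\le u'^2$, so the right side is at most $u'\big(u'(1-u')-\Delta\big)$. There are two cases.
\begin{itemize}
\item If $u\ge1$, then $\Delta\ge\beta(1)-\beta(u')=(1-u')(3+u')/4\ge u'(1-u')$. The right side is nonpositive.
\item If $u<1$, then $\Delta=(u-u')(2+u+u')/4\ge(u-u')/2$. The left side equals $uu'(2-u-u')/2$, and it exceeds the right side by at least
\[
\frac{u'}2\Big(u(2-u-u')-2u'(1-u')+(u-u')\Big)=\frac{u'}2(u-u')(3-u-2u')\ge0.\qedhere
\]
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The rates $\lambda_{t,i}$ depend only on earlier types, so they are independent of $k_t$. Let $w_{t,k,S}(i)$ denote the weights $w_S(i)$ of the valuation $v_{t,k}$. Lemmas~\ref{lem:gap} and~\ref{lem:super} give
\[
\E\Big[\sum_tF_t(c_t)\Big]\ge\sum_{t,k,S}x^*_{t,k,S}\sum_{i\in S}\E[1-e^{-\lambda_{t,i}}]\,w_{t,k,S}(i)\ge(1-e^{-3/4})\cdot\lp(x^*).
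\]
Once $x^*$ and its marginals are computed, each arrival takes $O(m)$ operations.
\end{proof}

\section{Hard Instances for XOS Agents}\label{sec:xos}

\begin{Theorem}\label{thm:xos}
For every $\delta\in(0,1)$, it is NP-hard to distinguish $\opt\ge2-\delta$ from $\opt\le1+2\delta$ for XOS agents. This holds with two agents and with explicit valuations whose demand oracles run in polynomial time. Consequently, for every constant $\epsilon>0$, no randomized polynomial-time algorithm is a $(0.5+\epsilon)$-approximation unless $\mathsf{NP}\subseteq\mathsf{BPP}$.
\end{Theorem}

In the integrality gap of~\cite[Example 5.2]{STW26}, the last agent wants one block of a random partition, and no small set of reserved items is useful to her. In our instance such a set may exist, but deciding whether it does is hard. We use product partitions, in the spirit of Feige's partition systems~\cite{Fei98}, and reduce from Label Cover.

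\begin{Lemma}[Label Cover~\cite{ALMSS98,Raz98,Fei98}]\label{lem:lc}
For every $\eta>0$ there are integers $L$ and $D$ for which the following problem is NP-hard. The input is a bipartite graph with sides $\mathcal U$ and $[K]$, and a map $f_{uk}:[L]\to[L]$ for each edge $uk$. All vertices of $\mathcal U$ have the same degree, and all vertices of $[K]$ have degree $D$. A labeling $\sigma$ of the vertices by $[L]$ satisfies $uk$ if $f_{uk}(\sigma_u)=\sigma_k$. The task is to distinguish the case where some labeling satisfies every edge from the case where none satisfies more than an $\eta$ fraction.
\end{Lemma}

\begin{Example}\label{ex:xos}
Let $d=\lceil1/\delta\rceil$, and take a Label Cover instance with $\eta=\delta^3/d$. The items are the pairs $(u,\omega)\in\mathcal U\times[d]^L$. For a set $S$ of items and a uniformly random $\omega\in[d]^L$, define
\[
\mu_u(S)=\pr[(u,\omega)\in S],\qquad\mu_{u,j}(S)=\pr[(u,\omega)\in S\mid\omega_j=1]\quad(j\in[L]).
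\]
Agent $1$ has the additive valuation $v_1(S)=|S|/m$. Agent $2$ has a uniformly random type $k\in[K]$, and
\[
v_{2,k}(S)=\max_{\sigma\in[L]}\ \frac1D\sum_{u\sim k}\ \max_{j:\,f_{uk}(j)=\sigma}\mu_{u,j}(S).
\]
Here $u\sim k$ ranges over the neighbors of $k$, and an empty maximum is $0$.
\end{Example}

\begin{proof}[Proof of Theorem~\ref{thm:xos}]
Each $\mu_{u,j}$ is additive, so $v_{2,k}$ is a maximum of at most $L^{D+1}$ additive functions. It is therefore XOS, and a demand query is answered by trying each of these functions. The instance has polynomial size.

\paragraph{Completeness.}
Suppose $\sigma$ satisfies every edge. Reserve $A=\{(u,\omega):\omega_{\sigma_u}=1\}$ for agent $2$, and give the other items to agent $1$. Then $v_{2,k}(A)=1$ for every $k$, so the reward is $2-1/d\ge2-\delta$.

\paragraph{Soundness.}
Suppose no labeling satisfies more than an $\eta$ fraction of the edges. The optimal online algorithm leaves some fixed set $A$ for agent $2$, chosen before her type is known. Thus
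\[
\opt=1-|A|/m+\E_k[v_{2,k}(A)].
\]
The functions $\chi_j(\omega)=(d\cdot\one[\omega_j=1]-1)/\sqrt{d-1}$ are orthonormal under the uniform measure on $[d]^L$. The inner product of $\chi_j$ with $\one[(u,\omega)\in A]$ is $(\mu_{u,j}(A)-\mu_u(A))/\sqrt{d-1}$. By Bessel's inequality, the list
\[
\mathcal L_u=\{j:\mu_{u,j}(A)>\mu_u(A)+\delta\}
\]
has at most $d/\delta^2$ elements.

Let $\sigma_k$ attain the outer maximum in $v_{2,k}(A)$. Call an edge $uk$ \emph{good} if $f_{uk}(j)=\sigma_k$ for some $j\in\mathcal L_u$. Labeling each $u$ by a uniform element of $\mathcal L_u$, when this list is nonempty, satisfies each good edge with probability at least $\delta^2/d$. So the fraction of good edges is at most $\eta d/\delta^2=\delta$.

The inner maximum in $v_{2,k}(A)$ is at most $1$ on a good edge, and at most $\mu_u(A)+\delta$ on any other edge. By regularity, $\mu_u(A)$ averages to $|A|/m$ over the edges. Hence $\E_k[v_{2,k}(A)]\le|A|/m+2\delta$, and $\opt\le1+2\delta$.

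\paragraph{Consequence for algorithms.}
Let $\epsilon\le1/2$ and take $\delta=\epsilon/2$. A $(0.5+\epsilon)$-approximation earns at least $(0.5+\epsilon)(2-\delta)\ge1+1.5\epsilon$ in the first case, and at most $1+\epsilon$ in the second. Rewards lie in $[0,2]$, so $O(\epsilon^{-2})$ simulated runs distinguish the two cases with bounded error.
\end{proof}

\end{document}
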